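\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\hmu}{\hat\mu}
\newcommand{\bg}{\bar\gamma}
\newcommand{\hF}{h_{\mathrm{Fur}}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Jac}{Jac}
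\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}

\title{Measure rigidity for random dynamics in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed manifold and let $\nu$ be a probability measure on $\Diff^2(M)$ with a finite logarithmic moment. We prove that an ergodic $\nu$-stationary measure is finitely supported or SRB, unless the derivative preserves a measurable family of probability measures on $k$-planes, $0<k<\dim M$, along which volume does not grow. We do not assume positive entropy, hyperbolicity, or an invariant volume. When a volume is preserved and some exponent is positive, the SRB alternative improves to absolute continuity.

The proof shows that the tangent measures of a stationary measure are products along the Oseledets splitting. This also gives a stiffness theorem for $C^1$ diffeomorphisms: the Furstenberg entropy is at most the rate at which volume is contracted along some invariant subbundle.
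\end{abstract}

\maketitle

\section{Introduction}

A single hyperbolic diffeomorphism preserves many fractal measures. A measure that is compatible with several non-commuting diffeomorphisms has much less freedom. Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} and Benoist and Quint \cite{BQ} made this precise on tori and homogeneous spaces: for sufficiently irreducible random walks, every ergodic stationary measure is finitely supported or Haar.

Brown and Rodriguez Hertz found the nonlinear counterpart on surfaces. They proved in \cite{BRH1} that an ergodic stationary measure of positive entropy is SRB unless its stable distribution is non-random. In \cite{BRH2} they replaced positive entropy by hyperbolicity and added finite support as a third alternative. Neither result requires an invariant volume.

In higher dimensions, the classification theorems we know of concern walks that preserve a volume or nearly do. Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFRH1} treat finitely supported walks by $C^\infty$ diffeomorphisms. They show that a stationary measure is invariant if no invariant subbundle has a negative sum of exponents. They also show that, for volume-preserving walks that are uniformly expanding in every dimension, hyperbolic ergodic measures are finitely supported or absolutely continuous. Their sequel \cite{BEFRH2} gives criteria for absolute continuity that allow zero exponents but require uniform gaps. B\'enard and Zhang \cite{BZ} prove uniqueness and equidistribution for $C^2$ walks close to volume-preserving ones, under gap, pinching and ergodicity conditions. For contracting affine systems, the related problem of computing dimension is treated in all dimensions by Li, Pan and Zhang \cite{LPZ}.

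In this article we extend the theorem of Brown and Rodriguez Hertz to every dimension, with their regularity and moment hypotheses and with no assumption on entropy, exponents or volume. On closed manifolds we also extend the stiffness theorem of \cite{BEFRH1} to $C^1$ diffeomorphisms and remove hyperbolicity from its absolute continuity theorem.

Like the drift arguments of \cite{BQ,EM,BRH1}, the proof compares two futures with a common past. We make the comparison on tangent measures, using distributions of the kind studied in \cite{MP,Ho}. On these the dynamics is linear and commutes with dilation. The resulting action of rank two forces a product structure, as in the work of Einsiedler and Katok \cite{EK}. A measure that is a product in two different ways is invariant under translations. To return from tangent measures to entropy we use the theory of Ledrappier and Young, an argument of Ma\~n\'e \cite{Ma} combined with local entropy averages \cite{HS}, and a discrete form of the div--curl lemma of Murat and Tartar \cite{Mu}.

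\section{Preliminary definitions and constructions}

Let $M$ be a closed $C^\infty$ manifold of dimension $d$. We embed $M$ in some $\R^D$ and give it the induced Riemannian metric. We write $|\cdot|$ for the Euclidean norm and $B(x,r)$ for the closed Euclidean ball. For $r\in\{1,2\}$ we consider Borel probability measures $\nu$ on $\Diff^r(M)$ with
\begin{equation}\tag{$\ast_r$}
\int \log^+|f|_{C^r}+\log^+|f^{-1}|_{C^r}\,d\nu(f)<\infty .
\end{equation}
The function $\kappa(f)=\log\max\{\Lip f,\Lip f^{-1}\}$, defined using the Euclidean distance, is then non-negative, subadditive and integrable.

A probability measure $\hmu$ on $M$ is \emph{$\nu$-stationary} if $\int f_*\hmu\,d\nu(f)=\hmu$. It is \emph{almost surely invariant} if $f_*\hmu=\hmu$ for $\nu$-a.e.\ $f$. Throughout, $\hmu$ is an \emph{ergodic} stationary measure, that is, an extreme point of the set of stationary measures. Given $\omega=(f_0,f_1,\dots)$ with law $\nu^\N$, put $f^n_\omega=f_{n-1}\circ\dots\circ f_0$. The \emph{entropy} and the \emph{Furstenberg entropy} of $\hmu$ are
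\[
h=\sup_{\cP}\lim_{n\to\infty}\frac1n\int H_{\hmu}\Big(\bigvee_{k<n}(f^k_\omega)^{-1}\cP\Big)d\nu^\N(\omega),\qquad
\hF=\int \mathrm{KL}(f_*\hmu\,\|\,\hmu)\,d\nu(f).
\]
Here $\cP$ ranges over finite partitions of $M$, and $\mathrm{KL}$ is relative entropy. Thus $\hF=0$ exactly when $\hmu$ is almost surely invariant.

Let $\lambda_1>\dots>\lambda_\ell$ be the Lyapunov exponents, let $d_j$ be their multiplicities, and let $u\ge0$ be the number of positive ones. We write $E^{\ge j}_\omega(x)\subset T_xM$ for the space of vectors whose forward exponent is at most $\lambda_j$. We put $E^{cs}_\omega(x)=E^{\ge u+1}_\omega(x)$, which is zero if $u=\ell$.

Under $(\ast_2)$, the measure $\hmu$ is \emph{SRB} if its lift to the skew product of Section~\ref{sec:skew} has absolutely continuous conditional measures on unstable manifolds. This condition is vacuous when $u=0$.

\begin{proposition}[{\cite[Theorem VI.1.1]{LQ}}]\label{prop:SRB}
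Under $(\ast_2)$, the measure $\hmu$ is SRB if and only if $h=\sum_{j\le u}\lambda_jd_j$.
\end{proposition}

An \emph{invariant subbundle} is a $\hmu$-measurable field of subspaces $U(x)\subset T_xM$ with $D_xf\,U(x)=U(fx)$ for $(\nu\times\hmu)$-a.e.\ $(f,x)$. We also need subbundles that are defined only up to a random choice in each fiber.

\begin{definition}
A \emph{virtual subbundle} of rank $k$ is a $\hmu$-measurable family of probability measures $\varrho_x$ on the Grassmannians of $k$-planes in $T_xM$, such that $(D_xf)_*\varrho_x=\varrho_{fx}$ for $(\nu\times\hmu)$-a.e.\ $(f,x)$. Its \emph{volume growth} is
\[
\beta(\varrho)=\iiint\log\Jac(D_xf|_U)\,d\varrho_x(U)\,d\nu(f)\,d\hmu(x).
\]
It is \emph{proper} if $0<k<d$, and \emph{non-expanded} if $\beta(\varrho)\le0$.
\end{definition}

An invariant subbundle $U$ is the special case $\varrho_x=\delta_{U(x)}$, and $\beta(U)$ is then the sum of the exponents on $U$. A finite union of subbundles permuted by the dynamics is another example.

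\section{Statement of results}

Our main result is the following trichotomy.

\begin{theorem}\label{thm:main}
Let $M$ be a closed manifold, let $\nu$ satisfy $(\ast_2)$, and let $\hmu$ be an ergodic $\nu$-stationary measure. Then at least one of the following holds:
\begin{enumerate}
\item there is a proper non-expanded virtual subbundle;
\item $\hmu$ is finitely supported;
\item $\hmu$ is SRB.
\end{enumerate}
If all positive exponents are simple, or all non-positive exponents are simple, then the virtual subbundle in \textup{(1)} may be taken to be an invariant subbundle. In particular this is so whenever $d\le3$.
\end{theorem}

Suppose $d=2$ and $\lambda_1>0\ge\lambda_2$. A non-expanded invariant line field must then equal $E^{cs}$, so (1) says that $E^{cs}_\omega(x)$ does not depend on $\omega$. Hence Theorem~\ref{thm:main} contains the dichotomy of \cite{BRH1} and the trichotomy of \cite{BRH2}. It also covers the case $\lambda_2=0$, which they exclude.

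Following \cite{BEFRH1}, call $\nu$ \emph{uniformly expanding in dimension $k$} if there are $N$ and $c>0$ such that $\int\log\Jac(D_xg|_U)\,d\nu^{*N}(g)\ge c$ for every $x$ and every $k$-plane $U\subset T_xM$. Then $\beta(\varrho)\ge c/N$ for every virtual subbundle of rank $k$, and we obtain the following.

\begin{corollary}\label{cor:UE}
Suppose $\nu$ satisfies $(\ast_2)$ and is uniformly expanding in dimension $k$ for $1\le k\le d-1$. Then every ergodic stationary measure is finitely supported or SRB.
\end{corollary}

Part of the argument uses only one derivative.

\begin{theorem}\label{thm:stiff}
Let $\nu$ satisfy $(\ast_1)$ and let $\hmu$ be an ergodic $\nu$-stationary measure. There is an invariant subbundle $U$, possibly zero or all of $TM$, with
\[
\hF\le-\beta(U).
\]
In particular, if no invariant subbundle has a negative sum of exponents, then $\hmu$ is almost surely invariant.
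\end{theorem}

The last assertion is proved in \cite{BEFRH1} for finitely supported $\nu$ on $\Diff^\infty(M)$. Theorem~\ref{thm:stiff} also implies $\hF\le\sum_{\lambda_j<0}|\lambda_j|d_j$. That bound is proved in \cite{BRH3} for discrete $\nu$ of finite entropy on $\Diff^{1+\alpha}(M)$, where it is noted that the $C^1$ case does not appear in the literature.

Finally, we promote the SRB property to absolute continuity.

\begin{theorem}\label{thm:ac}
In the setting of Theorem~\ref{thm:main}, assume that $\lambda_1>0$, that $\hmu$ is not finitely supported, and that there is no proper non-expanded virtual subbundle.
\begin{enumerate}
\item Either $\hmu$ is absolutely continuous, or some proper invariant subbundle almost surely contains the unstable space.
\item If $\nu$-a.e.\ $f$ preserves a given smooth volume, then $\hmu$ is the normalized restriction of that volume to an almost surely invariant set.
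\end{enumerate}
\end{theorem}

\begin{remark}
One would like alternative (1) of Theorem~\ref{thm:main} always to produce an invariant subbundle. We do not prove this when $d\ge4$ and there are multiple exponents both among the positive and among the non-positive ones. The difficulty is that the tangent measures of $\hmu$ could a priori alternate, as the scale varies, between subspaces that the dynamics permutes. This does not affect Corollary~\ref{cor:UE} or Theorem~\ref{thm:stiff}. Also, unlike \cite{BEFRH1,BEFRH2}, we treat only compact manifolds.
\end{remark}

\section{Background and notation}\label{sec:skew}

\subsection{The skew product}
Let $\Sigma$ be the space of sequences $\xi=(f_k)_{k\in\Z}$, with the measure $\nu^\Z$. We call $\omega=(f_k)_{k\ge0}$ the \emph{future} and $(f_k)_{k<0}$ the \emph{past}. On $X=\Sigma\times M$, let $F$ shift $\xi$ and send $x$ to $f_0x$. For $n\in\Z$ we write $f^n=f^n_\xi$ for the action of $F^n$ on the fiber. We always write $p=(\xi,x)$.

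Let $\mu$ be the natural extension of $\nu^\N\times\hmu$; see \cite[Chapter I]{LQ}. It is ergodic and its fiber entropy is $h$. Under $\mu$, the future is independent of the pair formed by the past and $x$. If $\hmu$ is almost surely invariant, then $\mu=\nu^\Z\times\hmu$.

Let $T_xM=\bigoplus_jE^j(p)$ be the Oseledets splitting, and write $v=\sum v_j$ accordingly. The \emph{unstable space} $E^u=\bigoplus_{j\le u}E^j$ depends only on $x$ and the past.

Given a measurable partition $\eta$ of $X$, let $\sigma^\eta_p$ be the projection to $M$ of the conditional measure of $\mu$ on $\eta(p)$. Put
\[
\Phi^\eta(p,t)=-\log\sigma_p^\eta\big(B(x,e^{-t})\big),\qquad t\in\R .
\]
The superscript $0$ denotes the trivial partition, so that $\sigma^0_p=\hmu$.

\subsection{Measures on Euclidean space}
For probability measures $\sigma,\sigma'$ on $\R^D$ and $0<r\le R$, a partition into cubes of diameter $r$ gives
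\begin{equation}\label{eq:doubling}
\int\frac{\sigma'(B(x,R))}{\sigma(B(x,r))}\,d\sigma(x)\le C(R/r)^D .
\end{equation}
Hence, uniformly in $\eta$, $t$ and $s\ge0$,
\begin{equation}\label{eq:tail}
\mu\{p:\Phi^\eta(p,t+s)-\Phi^\eta(p,t)>Ds+K\}\le Ce^{-K}.
\end{equation}
This bound supplies most of the uniform integrability needed below. In particular it applies to $\Phi^\eta(\cdot,t)/t$ for $t\ge1$, because $\Phi^\eta$ vanishes for very negative $t$.

Let $\cM$ be the space of non-zero Radon measures on $\R^D$ that integrate $e^{-c|v|^2}$ for every $c>0$, taken modulo positive scalars. We write $\simeq$ for proportionality. Normalize by $\int e^{-|v|^2}dm=1$, and say that $m_n\to m$ if $e^{-c|v|^2}m_n\to e^{-c|v|^2}m$ weakly for every $c>0$. Then $\cM$ is a Polish space on which the affine group acts continuously. For every $K$, the set of $m$ with $m(B(0,2^k))\le K2^{(D+1)k}m(B(0,1))$ for all $k\ge0$ is precompact. We write $m^v(A)=m(A+v)$.

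\subsection{Pesin theory and leafwise measures}
In this subsection we assume $(\ast_2)$. For each small $\eps>0$ there are Lyapunov charts \cite[Section VI.3]{LQ}. These consist of a measurable function $l\ge1$ on $X$, with $l\circ F^{\pm1}\le e^\eps l$, and norms $\|v\|_p=\sum_j\|v_j\|_p$, with $|v|\le\|v\|_p\le l(p)|v|$, such that
\[
e^{\lambda_j-\eps}\|v\|_p\le\|D_xf_0v\|_{Fp}\le e^{\lambda_j+\eps}\|v\|_p\qquad(v\in E^j(p))
\]
and
\[
\|\exp_{f_0x}^{-1}f_0\exp_xv-D_xf_0v\|_{Fp}\le l(p)\|v\|_p^2\qquad(\|v\|_p\le1/l(p)).
\]

If $\lambda_k>0$, put $J_k=\{1,\dots,k\}$ and $F_k=F$. If $\lambda_k<0$, put $J_k=\{k,\dots,\ell\}$ and $F_k=F^{-1}$. In either case let $\mathcal W^k(p)\subset\{\xi\}\times M$ be the strong unstable or strong stable manifold tangent to $\bigoplus_{j\in J_k}E^j(p)$. The next theorem is due to Ledrappier and Young \cite{LY2}. For random diffeomorphisms see \cite{LY3}, and see \cite{QQX} for stationary compositions, which covers both $F$ and $F^{-1}$.

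\begin{theorem}\label{thm:LY}
There are numbers $\bg_k\in[0,d_k]$ and measurable partitions $\eta_k$ of $X$, defined for $\lambda_k\ne0$, with the following properties.
\begin{enumerate}
\item Almost every atom $\eta_k(p)$ is a precompact neighborhood of $p$ in $\mathcal W^k(p)$, and $F_k^{-1}\eta_k$ refines $\eta_k$.
\item Almost surely $\Phi^{\eta_k}(p,t)/t\to\delta_k:=\sum_{j\in J_k}\bg_j$ as $t\to\infty$.
\item $H_\mu(F_k^{-1}\eta_k\mid\eta_k)=\sum_{j\in J_k}|\lambda_j|\bg_j$.
\item $h=\sum_{\lambda_j>0}\lambda_j\bg_j=\sum_{\lambda_j<0}|\lambda_j|\bg_j$.
\end{enumerate}
\end{theorem}

We also use the maximal inequality of \cite[Section 4.1]{LY1}. If $\alpha$ is a countable partition of a probability space $(\R^D,\sigma)$, then
\begin{equation}\label{eq:max}
\int\sup_{r>0}\Big(-\log\frac{\sigma(\alpha(x)\cap B(x,r))}{\sigma(B(x,r))}\Big)d\sigma(x)\le H_\sigma(\alpha)+C .
\end{equation}

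\subsection{Invariant subbundles}
The next lemma is in the spirit of Furstenberg and Kifer \cite{FK}, and its first part is the Harder--Narasimhan argument. For a subspace $U\subset T_xM$, the mean growth rate of volume on $U$ is
\[
\beta_x(U)=\lambda_1\dim U-\sum_{j\ge2}(\lambda_{j-1}-\lambda_j)\int\dim\big(U\cap E^{\ge j}_\omega(x)\big)\,d\nu^\N(\omega).
\]

\begin{lemma}\label{lem:FK}
Assume $(\ast_1)$.
\begin{enumerate}
\item There is an invariant subbundle $U_0$ with $\beta(U_0)=\min_U\beta_x(U)$ for a.e.\ $x$.
\item Either $E^{cs}$ contains a non-zero invariant subbundle, or for a.e.\ $x$ and every $v\ne0$ the probability $q_x(v)=\nu^\N\{\omega:v\in E^{cs}_\omega(x)\}$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $\beta_x$ is lower semicontinuous and satisfies
\[
\beta_x(U+U')+\beta_x(U\cap U')\le\beta_x(U)+\beta_x(U').
\]
So it has a largest minimizer $U_0(x)$. Since $\beta_x(U)=\int\beta_{fx}(D_xfU)\,d\nu(f)$, the minimum is a bounded superharmonic function of $x$. It is therefore constant, by stationarity and ergodicity. The same identity now gives $D_xfU_0(x)\subset U_0(fx)$ almost surely. By stationarity the dimensions are equal.

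(2) The function $q_x$ is upper semicontinuous on projective space, and $q_x(v)=\int q_{fx}(D_xfv)\,d\nu(f)$. As in (1), its maximum is a constant $q$, and maximizers are almost surely sent to maximizers. For a maximizer $v$, the martingale $q_{f^nx}(D_xf^nv)$ is thus identically $q$. It converges to the indicator of $\{v\in E^{cs}\}$, so $q\in\{0,1\}$. If $q=1$, the vectors with $q_x(v)=1$ form a non-zero invariant subbundle of $E^{cs}$.
\end{proof}

\section{The main lemma and proof of Theorems \ref{thm:main} and \ref{thm:stiff}}

In the following lemma $m$ is a tangent measure of $\hmu$ at $x$, and $\gamma_j$ is its dimension in the direction $E^j$. We write $\lambda\cdot\gamma=\sum_j\lambda_j\gamma_j$.

\begin{lemma}[Main Lemma]\label{lem:main}
Assume $(\ast_1)$. There are a measurable family of probability measures $Q_x$ on $\cM$, concentrated on measures carried by $T_xM$, measurable subspaces $W(x,m)\subset T_xM$, and measurable functions $\gamma_j(p,m)\in[0,d_j]$. Almost surely they satisfy
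\[
(D_xf)_*Q_x=Q_{fx},\qquad D_xf\,W(x,m)=W(fx,(D_xf)_*m).
\]
When $p$ has law $\mu$ and $m$ has conditional law $Q_x$ given $p$, the following hold.
\begin{enumerate}
\item Almost surely $W=\bigoplus_jW_j$, where $W_j=W\cap E^j(p)$. Moreover $\dim W_j\le\gamma_j$ for $j\le u$, and $\gamma_j\le\dim W_j$ for $j>u$.
\item $\hF\le-\E[\lambda\cdot\gamma]$.
\item If $\gamma=0$ almost surely, then $\hmu$ is finitely supported or $E^{cs}$ contains a non-zero invariant subbundle.
\item If $(\ast_2)$ holds and $\hmu$ is not SRB, there is $i\le u$ such that $w=d_i-\gamma_i$ satisfies
\[
\E[w]>0\qquad\text{and}\qquad\E[w\;\lambda\cdot\gamma]\le-\lambda_i\Var(\gamma_i).
\]
\end{enumerate}
\end{lemma}

The lemma is proved in Sections~\ref{sec:prep} and~\ref{sec:proof}. We first deduce the theorems. Note that part (1) implies
\begin{equation}\label{eq:growth}
\sum_j\lambda_j\dim W_j\le\lambda\cdot\gamma .
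\end{equation}

\subsection{Proof of Theorem \ref{thm:stiff}}
The future is independent of $(x,m)$. So the left side of \eqref{eq:growth} has expectation $\E[\beta_x(W)]$. By Lemma~\ref{lem:FK}(1) and Lemma~\ref{lem:main}(2),
\[
\beta(U_0)\le\E[\beta_x(W)]\le\E[\lambda\cdot\gamma]\le-\hF .\pushQED{\qed}\qedhere\popQED
\]

\subsection{Proof of Theorem \ref{thm:main}}
Suppose $\hmu$ is not SRB. Then $u\ge1$. Let $i$ and $w$ be given by Lemma~\ref{lem:main}(4). On the event $\{w>0\}$ we have $\dim W_i<d_i$. There are two cases.

\emph{Case 1. With positive probability, $w>0$, $W\ne0$ and $\sum\lambda_j\dim W_j\le0$.}
Then there are integers $k_j$, not all zero, with $k_i<d_i$ and $\sum\lambda_jk_j\le0$, such that the event $Z=\{\dim W_j=k_j\text{ for all }j\}$ has positive probability.

The numbers $\dim(W\cap E^{\ge j}_\omega(x))$ are invariant functions on the path space of the stationary Markov chain $(x,m)\mapsto(fx,(D_xf)_*m)$. Such functions depend only on the initial state \cite[Section I.2]{Ki}. So $Z$ is an invariant set of pairs $(x,m)$, and $Q_x(Z)$ is a positive constant by ergodicity. The law $\varrho_x$ of $W$ under $Q_x(\,\cdot\mid Z)$ is a proper virtual subbundle, and $\beta(\varrho)=\sum\lambda_jk_j\le0$.

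The span $U^+(x)$ and the intersection $U^-(x)$ of the planes in $\supp\varrho_x$ are invariant subbundles. Like $W$, they split along the Oseledets spaces.

Suppose the positive exponents are simple. Then $W\cap E^u$ is the same proper subspace of $E^u$ for $\varrho_x$-a.e.\ $W$, so it equals $U^+\cap E^u$. Hence $U^+$ is proper. It exceeds $W$ only in directions with non-positive exponents, so $\beta(U^+)\le\beta(\varrho)\le0$.

Suppose the non-positive exponents are simple. Then $W\cap E^{cs}$ is the same for $\varrho_x$-a.e.\ $W$, so it equals $U^-\cap E^{cs}$. It is non-zero because $\beta(\varrho)\le0$. Hence $U^-$ is proper, and $\beta(U^-)\le\beta(\varrho)\le0$.

\emph{Case 2. Otherwise.}
Almost surely on $\{w>0\}$, either $\lambda\cdot\gamma>0$ by \eqref{eq:growth}, or $W=0$. If $W=0$, then $\gamma_j=0$ for $j>u$. So on $\{w>0\}$ we have $\lambda\cdot\gamma\ge0$, with equality only if $\gamma=0$.

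Lemma~\ref{lem:main}(4) now forces $\gamma=0$ on $\{w>0\}$ and $\Var(\gamma_i)=0$. Thus $w$ is a positive constant, and $\gamma=0$ almost surely. By Lemma~\ref{lem:main}(3), either $\hmu$ is finitely supported or $E^{cs}$ contains a non-zero invariant subbundle. Such a subbundle is non-expanded, and it is proper because $u\ge1$. \qed

\section{Proof of Lemma \ref{lem:main}: preparatory lemmas}\label{sec:prep}

\subsection{Finiteness of the Furstenberg entropy}
The finiteness in the next lemma is known; see the account in \cite{BRH3}. We need the inequality that comes with its proof.

\begin{lemma}\label{lem:fur}
Assume $(\ast_1)$. Then $\hF<\infty$, and so $f_*\hmu\ll\hmu$ for $\nu$-a.e.\ $f$. For each $n\ge1$, the integrals
\[
A_n(r)=\int\log\frac{\hmu\big((f^n)^{-1}B(f^nx,r)\big)}{\hmu(B(x,r))}\,d\mu
\]
are bounded below, and $\liminf_{r\to0}A_n(r)\ge n\hF$.
\end{lemma}

\begin{proof}
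Write $g=f^n$, which is independent of $x$. By stationarity, $\log\hmu(B(x,r))$ and $\log\hmu(B(gx,r))$ have the same finite integral. Hence
\[
A_n(r)=\int\log R_r\,d\mu,\qquad R_r=\frac{g_*\hmu(B(gx,r))}{\hmu(B(gx,r))}.
\]
By \eqref{eq:doubling} we have $\int R_r^{-1}d\mu\le C$, so the negative parts of $\log R_r$ are uniformly integrable. By Besicovitch's differentiation theorem, $R_r$ converges almost surely to $(dg_*\hmu/d\hmu)(gx)\in(0,\infty]$. Fatou's lemma gives
\[
\liminf_{r\to0}A_n(r)\ge\int\mathrm{KL}(g_*\hmu\,\|\,\hmu)\,d\nu^{*n}(g).
\]
On the other hand, $g^{-1}B(gx,r)\subset B(x,e^{\kappa(g)}r)$. So $A_1(r)\le D\int\kappa\,d\nu+C$ by \eqref{eq:doubling}, and $\hF<\infty$. The chain rule for Radon--Nikodym derivatives and stationarity now show that the right side above equals $n\hF$.
\end{proof}

\subsection{Positivity of dimension}
The next lemma is a non-uniform version of the Margulis function argument \cite{EMa}. The ergodic theorem takes the place of uniform expansion.

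\begin{lemma}\label{lem:posdim}
Assume $(\ast_1)$. Suppose that $\hmu$ is almost surely invariant and non-atomic, and that $E^{cs}$ contains no non-zero invariant subbundle. Then
\[
\liminf_{t\to\infty}\frac1t\int\Phi^0(p,t)\,d\mu>0.
\]
\end{lemma}

\begin{proof}
The hypothesis implies $u\ge1$. Put $c=\lambda_u/2$. If $v_N\to v\notin E^{cs}_\omega(x)$, then $\liminf\frac1N\log|D_xf^Nv_N|\ge\lambda_u$. So Lemma~\ref{lem:FK}(2) and compactness of the unit sphere give, for a.e.\ $x$,
\[
\theta_N(x):=\sup_{|v|=1}\nu^{*N}\{g:|D_xg\,v|<e^{cN}\}\longrightarrow0 .
\]
Put $K=1+2\int\kappa\,d\nu$ and $\delta=c/(10(K+c))$, and choose $\theta>0$ with $\theta^\delta\le1/4$. Call a pair $(g,x)$ \emph{regular} if
\begin{itemize}
\item $\kappa(g)\le KN$ and $\theta_N(x)\le\theta$;
\item $|gy-gx|\ge\frac12|D_xg(\exp_x^{-1}y)|$ for all $y\in M$ with $|y-x|\le\rho$.
\end{itemize}
Define $\psi(p)=\kappa(f^N)+cN$ if $(f^N,x)$ is not regular, and $\psi(p)=0$ otherwise. The functions $\kappa(f^N)/N$ are uniformly integrable. So we can take $N$ large, and then $\rho$ small, to ensure that $\log2\le cN/10$ and $\int\psi\,d\mu\le cN/20$. By the maximal ergodic inequality, there is a set $Y$ with $\mu(Y)\ge1/2$ on which
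\[
\sum_{k=1}^n\psi(F^{-kN}p)\le cNn/10\qquad\text{for all }n.
\]

Give $(\xi,x,y)$ the law $\nu^\Z\times\hmu\times\hmu$, which is invariant for the two-point motion. Put $r_k=|f^{-kN}x-f^{-kN}y|$. Say that \emph{block $k$ fails} if $\psi(F^{-kN}p)=0$, $0<r_k\le\rho$ and $r_{k-1}<\frac12e^{cN}r_k$. The map applied between times $-kN$ and $-(k-1)N$ is independent of the pair at time $-kN$ and of all earlier maps. So, given these, block $k$ fails with probability at most $\theta$. Hence the probability that at least $\delta n$ of the blocks $1,\dots,n$ fail is at most $2^n\theta^{\delta n}\le2^{-n}$.

Now suppose $p\in Y$ and $0<r_0\le e^{-t}$, with $t$ large. We claim that almost surely there is $n\ge c't$ with $r_n\ge r_0/2$ and $r_k\le\rho$ for all $k<n$. Here $c'>0$ is a constant. If some $r_k$ exceeds $\rho$, let $n$ be the first such index, and note that $\rho<r_n\le e^{(K+c)Nn}e^{-t}$. If not, the claim follows from Poincar\'e recurrence.

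If $n'$ of the blocks $1,\dots,n$ fail, then
\[
\log2\ge\sum_{k=1}^n\log\frac{r_{k-1}}{r_k}\ge n(cN-\log2)-\frac{cNn}{10}-(n'+1)(K+c)N .
\]
For large $t$ this forces $n'\ge\delta n$. Since $\hmu$ has no atoms, we conclude that
\[
\int_Y\hmu(B(x,e^{-t}))\,d\mu\le\sum_{n\ge c't}2^{-n}.
\]
By Markov's inequality there is $c''>0$ such that, for all large $t$, we have $\Phi^0(p,t)\ge c''t$ on a set of measure at least $1/4$.
\end{proof}

\subsection{Partitions adapted to Lyapunov charts}
The following construction is essentially Ma\~n\'e's \cite{Ma}.

\begin{lemma}\label{lem:bowen}
Assume $(\ast_2)$. For every small $\eps>0$ there are a countable partition $\cP$ of $X$ and a set $\Lambda$ with $\mu(\Lambda)>1-\eps$ such that $\cP_n=\bigvee_{k=0}^nF^{-k}\cP$ has the following properties.
\begin{enumerate}
\item $H_\mu(\cP_n\mid\omega)\le n(h+\eps)$ for all large $n$.
\item If $p\in\Lambda$, and $(\xi',y)\in\cP_n(p)$ has the same future as $p$, then $y=\exp_xv$ with
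\[
|v_1+\dots+v_i|\le\max\{\eps|v|,\ e^{-n(\lambda_i-\eps)}\}\qquad\text{for all }i\le u.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take Lyapunov charts with parameter $\eps/2$. Choose $l_0$ so that $\Lambda=\{l\le l_0\}$ has measure greater than $1-\eps$. Write $v_{\le i}=v_1+\dots+v_i$ and consider the cones $\{\|v_{\le i}\|\ge(\eps/l_0)\|v\|\}$. Let $\eps_1$ be small in terms of $\eps$ and $l_0$. Then on $\{|v|\le\eps_1/l(p)^2\}$, the map $\exp_{f_0x}^{-1}f_0\exp_x$ sends the cone at $p$ into the cone at $Fp$. For vectors in the cone it multiplies $\|v_{\le i}\|$ by at least $e^{\lambda_i-\eps}$.

For $p\in\Lambda$ with first return time $N(p)$ to $\Lambda$, put
\[
r'(p)=C_1+\sum_{0\le k<N(p)}(\kappa(f_k)+\eps),
\]
and put $r'=0$ off $\Lambda$. By Kac's formula $r'$ is integrable. If $C_1$ is large, two points of the fiber that are $e^{-r'(p)}$-close at $p\in\Lambda$ stay in the domains above until the next return.

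Let $r=\max\{\lceil r'\rceil,r_0\}$, where $r_0\in\N$. Let $\cP$ record the value $r(p)$ and the largest dyadic cube of diameter at most $e^{-r(p)}$ that contains $x$. Let $\cP'$ be the finite partition defined in the same way from the constant function $r_0$. Then
\[
H_\mu(\cP\mid\cP')\le H_\mu(r)+C\int(r-r_0)\,d\mu,
\]
which tends to zero as $r_0\to\infty$. For large $r_0$, part (1) therefore follows from the definition of $h$.

In part (2), the two orbits stay in the domains above up to time $n$. If $|v_{\le i}|>\eps|v|$, then $v$ lies in the cone, and so $e^{n(\lambda_i-\eps)}\|v_{\le i}\|_p\le1$.
\end{proof}

\section{Proof of Lemma \ref{lem:main}}\label{sec:proof}

Steps 1--4 use only $(\ast_1)$ and prove parts (1)--(3). Steps 5--7 prove part (4).

\subsection{Step 1: The tangent distribution}
For $y\in\R^D$, let $\hmu_{y,t}\in\cM$ be the image of $\hmu$ under $z\mapsto e^t(z-y)$. Let $p$ have law $\mu$, let $\tau$ be an independent exponential variable of mean one, and put $t=\tau T$. By \eqref{eq:doubling}, the laws of $(p,\tau,\hmu_{x,t})$ are tight. We fix a sequence $T\to\infty$ along which they converge, and we denote the limit by $(p,\tau,m)$.

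By Skorokhod's theorem we may realize all these variables on one probability space, with almost sure convergence. The law of $p$ does not depend on $T$. So, by Lusin's theorem, every measurable function of $p$ converges in probability. For this reason we use the same letters $p,\tau$ before and after the limit.

Before the limit, $\hmu_{x,t}$ is conditionally independent of $\xi$ given $x$. By the last remark this persists in the limit. So the conditional law $Q_x$ of $m$ given $p$ depends only on $x$. Clearly $m$ is carried by $T_xM$. Fatou's lemma and \eqref{eq:doubling} give
\begin{equation}\label{eq:moment}
\E\Big[\frac{m(B(0,R))}{m(B(0,r))}\Big]\le C(R/r)^D .
\end{equation}
In particular $0\in\supp m$.

\begin{lemma}\label{lem:Q}
The following hold for $\hmu$-a.e.\ $x$.
\begin{enumerate}
\item $Q_x$ is invariant under dilations.
\item $(D_xf)_*Q_x=Q_{fx}$ for $\nu$-a.e.\ $f$.
\item Let $P$ be a positive definite quadratic form on $T_xM$. Let $m$ have law $Q_x$, and let $Z$ be an independent Gaussian vector with density proportional to $e^{-P/2}$. Then the conditional law of $-Z$ given $m^Z$ is proportional to $e^{-P/2}m^Z$.
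\end{enumerate}
\end{lemma}

\begin{proof}
(1) For fixed $s$, the laws of $t$ and $t+s$ differ by $O(1/T)$ in total variation.

(2) By Lemma~\ref{lem:fur} we may fix $f$ with $f_*\hmu=J\hmu$. Let $x$ have law $\hmu$. Extend $D_xf$ measurably to an invertible linear map of $\R^D$. The three families
\[
\hmu_{fx,t},\qquad(f_*\hmu)_{fx,t},\qquad(D_xf)_*\hmu_{x,t}
\]
are tight. The first two are asymptotic in probability, because $fx$ is almost surely a Lebesgue point of $J$ with $J(fx)>0$. The last two are asymptotic because $f$ is differentiable. For bounded continuous $\Theta$, the expectation of $\Theta(fx,\hmu_{fx,t})$ equals that of $J(x)\Theta(x,\hmu_{x,t})$. Passing to the limit,
\[
\iint\Theta(fx,(D_xf)_*m)\,dQ_x\,d\hmu=\iint J(x)\Theta(x,m)\,dQ_x\,d\hmu=\iint\Theta(fx,m)\,dQ_{fx}\,d\hmu .
\]

(3) First let $P$ be a form on $\R^D$, and put $y=x+e^{-t}Z$. Then $(\hmu_{x,t})^Z=\hmu_{y,t}$. By Bayes' rule, the conditional law of $-Z=e^t(x-y)$ given $(y,t)$ is proportional to $e^{-P/2}\hmu_{y,t}$. Test this identity against bounded continuous functions of $(y,\hmu_{y,t},Z)$ and let $T\to\infty$. Since $y-x\to0$, we obtain (3) for a.e.\ $x$ and a countable dense set of forms. By continuity it holds for all forms. For a form on $T_xM$, apply this to its orthogonal sum with the Euclidean form on the normal space.
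\end{proof}

\subsection{Step 2: Product structure}

\begin{lemma}\label{lem:product}
Almost surely $m\simeq m_1\times\dots\times m_\ell$, where $m_j$ is a Radon measure on $E^j(p)$.
\end{lemma}

\begin{proof}
For a non-negative quadratic form $P$ on $T_xM$, let $\zeta_P$ be a centered Gaussian linear form with $\E[\zeta_P(v)^2]=P(v)$, independent of $m$. For positive definite $P$ put
\[
\cH_x(P)=-\int\E\Big[\log\int e^{\zeta_P(v)-P(v)/2}\,dm(v)\Big]dQ_x(m).
\]
By \eqref{eq:moment} this is finite for a.e.\ $x$. Differences of values of $\cH_x$ do not depend on how $m$ is normalized.

Write $\zeta_P=P(Z,\cdot)$, so that $Z$ is as in Lemma~\ref{lem:Q}(3). Let $U=-Z$, and let $\pi$ be the probability measure proportional to $e^{-P/2}m^Z$. For a form $R\ge0$, take $\zeta_{P+R}=\zeta_P+\zeta_R$ with independent summands. Then
\[
\cH_x(P+R)-\cH_x(P)=-\E\log\int e^{\zeta_R(v-U)-R(v-U)/2}\,d\pi(v).
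\]
Given $m^Z$, the vector $U$ has law $\pi$. So the right side is the conditional mutual information $I(U;Y_R\mid m^Z)$, where $Y_R$ is the sum of $R^{1/2}U$ and an independent standard Gaussian vector. Since $U$ itself is Gaussian,
\begin{equation}\label{eq:Hbound}
0\le\cH_x(P+R)-\cH_x(P)\le I(U;Y_R)=\tfrac12\log\frac{\det(P+R)}{\det P}.
\end{equation}
If $Y_R$ and $Y_{R'}$ have independent noises, the pair carries the same information as $Y_{R+R'}$. Therefore
\begin{equation}\label{eq:submod}
\cH_x(P+R)+\cH_x(P+R')-\cH_x(P)-\cH_x(P+R+R')=I(Y_R;Y_{R'}\mid m^Z)\ge0 .
\end{equation}

Fix $i<\ell$, and put $E=\bigoplus_{j\le i}E^j(p)$ and $E'=\bigoplus_{j>i}E^j(p)$. Given positive definite forms $P_0\le P_1$ on $E$ and $P_0'\le P_1'$ on $E'$, define
\begin{multline*}
\mathcal I_p([P_0,P_1]\times[P_0',P_1'])\\
=\cH_x(P_1\oplus P_0')+\cH_x(P_0\oplus P_1')-\cH_x(P_0\oplus P_0')-\cH_x(P_1\oplus P_1').
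\end{multline*}
This is additive under subdivision of either interval, and it is non-negative by \eqref{eq:submod}. So it increases when the intervals are enlarged.

Let a real number $a$ stand for the form $e^{2a}|\cdot|^2$. By Lemma~\ref{lem:Q}(1), for integers $a,b$ we have
\[
\mathcal I_p([a,a+1]\times[b,b+1])=\iota_p(a-b)
\]
for some function $\iota_p\ge0$. Summing over $b$ and using \eqref{eq:Hbound} gives $\sum_{s\in\Z}\iota_p(s)\le\dim E$.

Put $c=(\lambda_i-\lambda_{i+1})/4$ and $L=\lfloor cn\rfloor$. By Lemma~\ref{lem:Q}(2), $\mathcal I_{F^np}([0,L]\times[0,L])$ is the value of $\mathcal I_p$ on the intervals of forms pulled back by $D_xf^n$. By Oseledets' theorem, for large $n$ these intervals are contained in
\[
[n(\lambda_i-\tfrac c2),\,n(\lambda_1+\tfrac c2)+L]\qquad\text{and}\qquad[n(\lambda_\ell-\tfrac c2),\,n(\lambda_{i+1}+\tfrac c2)+L].
\]
These have length $O(n)$, and the first lies at least $2cn$ to the right of the second. Hence
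\[
L\,\iota_{F^np}(0)\le\mathcal I_{F^np}([0,L]\times[0,L])\le Cn\sum_{s\ge cn}\iota_p(s).
\]
So $\iota_{F^np}(0)\to0$ almost surely. By Poincar\'e recurrence, $\iota_p(0)=0$ almost surely.

By \eqref{eq:submod}, this says that noisy observations of the $E$- and $E'$-components of $U$ are independent under $\pi$. Gaussian characteristic functions do not vanish, so the components themselves are independent. The form $P$ used here splits along $E\oplus E'$. Hence $m$ is a product along $E\oplus E'$. As this holds for every $i$, the lemma follows.
\end{proof}

\subsection{Step 3: A non-random subspace}
Fix $p$ and apply Birkhoff's theorem to dilation by $e$, which preserves $Q_x$. The integrability comes from \eqref{eq:moment}. We find that the limits
\begin{equation}\label{eq:gamma}
\gamma_j(p,m)=\lim_{s\to\pm\infty}-\frac1s\log m_j(B(0,e^{-s}))
\end{equation}
exist and agree almost surely. Define
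\[
V(m)=\{v:m^v\simeq m\},\qquad S(m)=\operatorname{span}(\supp m).
\]
The set $V$ is a closed subgroup of $S$. Consider the infimum of $|v|$ over $v\in V$ outside the identity component. It lies in $(0,\infty]$, and a dilation multiplies it by the dilation factor. By Lemma~\ref{lem:Q}(1) it is almost surely infinite. So $V$ is a linear subspace.

By Lemma~\ref{lem:product}, $V=\bigoplus V_j$ and $S=\bigoplus S_j$ with $V_j\subset S_j\subset E^j(p)$. We claim that
\begin{equation}\label{eq:VS}
\dim V_j\le\gamma_j\le\dim S_j .
\end{equation}
The ball $B(0,2)$ contains at least $c\,r^{-\dim V_j}$ disjoint translates of $B(0,r)$ by vectors of $V_j$. Their $m_j$-measures are comparable, uniformly in $r\le1$. This gives the first inequality. For the second, recall that a Radon measure on an affine space of dimension $k$ has upper local dimension at most $k$ at almost every point. By Lemma~\ref{lem:Q}(3), the origin for $m$ is a typical point for its translate $m^Z$, so this applies at the origin.

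Now put
\[
W=V(m)+\big(S(m)\cap E^{cs}_\omega(x)\big)=\bigoplus_{j\le u}V_j\oplus\bigoplus_{j>u}S_j .
\]

\begin{lemma}
Almost surely, $W$ does not depend on $\omega$.
\end{lemma}

\begin{proof}
The future is independent of $(x,m)$ and the past. Fix $(x,m)$ and a past, and so fix $E=E^u$. Take two independent futures, with spaces $E'=E^{cs}_\omega(x)$ and $E''=E^{cs}_{\omega'}(x)$. By Lemma~\ref{lem:product}, almost surely
\[
m\simeq\alpha'\times\sigma'\ \text{ on }E\oplus E',\qquad m\simeq\alpha''\times\sigma''\ \text{ on }E\oplus E''.
\]
Let $A\colon E'\to E$ be the projection along $E''$. We disintegrate $m$ along the cosets $z+E$, $z\in E'$, and identify each coset with $E$. The first decomposition says that the conditional measure on $z+E$ is proportional to $\alpha'$. The second says that it is proportional to $(\alpha'')^{Az}$. Hence
\[
(\alpha'')^{Az}\simeq\alpha'
\]
for $\sigma'$-a.e.\ $z$, and by continuity for every $z\in\supp\sigma'$. Taking $z=0$ gives $\alpha''\simeq\alpha'$. Therefore $Az\in V$ for every $z\in\supp\sigma'$.

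These vectors $z$ span $S\cap E'$, and $z-Az\in E''$. Since $V\subset S$, we obtain
\[
S\cap E'\subset(V+E'')\cap S=V+(S\cap E'').
\]
Exchanging the two futures gives the reverse inclusion for $W$.
\end{proof}

So $W=W(x,m)$. It is equivariant because $V$, $S$ and $E^{cs}$ are. Together with \eqref{eq:VS}, this proves part (1) of Lemma~\ref{lem:main}.

\subsection{Step 4: Boxes, and the proof of parts (2) and (3)}
From now on, random variables may depend on $T$ and on an integer $L$. In every limit, $T\to\infty$ first and $L\to\infty$ afterwards. We write $Y\lesssim Y'$ if
\[
\lim_{L}\limsup_{T}\Prob(Y>Y'+\eps)=0\quad\text{for every }\eps>0,
\]
and we write $Y\approx Y'$ if also $Y'\lesssim Y$.

Let $\one=(1,\dots,1)$. For $a,b\in\R^\ell$ and a partition $\eta$, define
\[
C(a)=\exp_x\{v:|v_j|\le e^{-t-La_j}\text{ for all }j\},\qquad
I^\eta(a,b)=\frac1L\log\frac{\sigma_p^\eta(C(a))}{\sigma^\eta_p(C(b))}.
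\]
As $T\to\infty$, the ratio $\hmu(C(a))/\hmu(C(b))$ is eventually trapped between ratios of the $m$-measures of the corresponding linear boxes, enlarged or shrunk by a factor $2$. By Lemma~\ref{lem:product} and \eqref{eq:gamma}, it follows that
\begin{equation}\label{eq:I0}
I^0(a,b)\approx(b-a)\cdot\gamma .
\end{equation}

By Oseledets' theorem, for every $\eps>0$ the following holds with probability tending to one:
\begin{equation}\label{eq:sandwich}
\begin{gathered}
C((s+\eps)\one)\subset M\cap B(x,e^{-t-sL})\subset C((s-\eps)\one),\\
C(\pm\lambda+\eps\one)\subset(f^{\pm L})^{-1}B(f^{\pm L}x,e^{-t})\subset C(\pm\lambda-\eps\one).
\end{gathered}
\end{equation}

\emph{Part (2).} Let $Y$ be $1/L$ times the integrand of $A_L(e^{-t})$ in Lemma~\ref{lem:fur}. That lemma gives $\liminf_T\E[Y]\ge\hF$. By \eqref{eq:I0} and \eqref{eq:sandwich}, $Y\approx-\lambda\cdot\gamma$. Moreover
\[
LY\le\Phi^0(p,t)-\Phi^0(p,t-\kappa(f^L)),
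\]
and $f^L$ is independent of $x$. So the positive part of $Y$ is uniformly integrable by \eqref{eq:tail}. Hence $\hF\le-\E[\lambda\cdot\gamma]$.

\emph{Part (3).} Suppose $\gamma=0$. By part (2), $\hmu$ is almost surely invariant. If it has atoms, those of largest mass form a finite invariant set, which carries $\hmu$ by ergodicity. Suppose it has none. By \eqref{eq:I0}, \eqref{eq:sandwich} and \eqref{eq:tail},
\[
\frac1L\E[\Phi^0(p,t+L)-\Phi^0(p,t)]\longrightarrow\E[\one\cdot\gamma]=0 .
\]
Since $t$ is exponential with mean $T$, the left side equals $\E[\Phi^0(p,t)]/T+o(1)$ as $T\to\infty$. So the conclusion of Lemma~\ref{lem:posdim} fails, and $E^{cs}$ contains a non-zero invariant subbundle.

\subsection{Step 5: Comparison with conditional measures}
We now show that conditioning can only decrease $I(a,b)$.

\begin{lemma}\label{lem:compare}
There are finite partitions $\cZ_L$ of $X$ such that, whenever $a_j\le b_j$ for all $j$,
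\[
I^\eta(a,b)\lesssim(b-a)\cdot\gamma .
\]
This holds for every fixed measurable partition $\eta$. It also holds for every family of partitions $\eta=\eta_{L,T}$ that refine $\cZ_L$.
\end{lemma}

\begin{proof}
Choose $\cZ_L$ with one exceptional element, of measure at most $1/L$, and with $x$ and the Oseledets splitting nearly constant on every other element $Z$. Precisely, we require a chart and a fixed splitting of that chart with the following property. For $p\in Z$, $|a|\le L$ and $t$ large, $C(a)$ lies between $1/2$ and $2$ times the corresponding box of the fixed splitting, centered at $x$.

Tile the chart by products of dyadic cubes in the factors of the fixed splitting. This gives partitions $\mathcal A_a$ with two properties: $\mathcal A_b$ refines $\mathcal A_a$, and $C(a)$ contains $\mathcal A_a(x)$ and is covered by $O_d(1)$ neighboring cells. As in \eqref{eq:doubling}, every probability measure $\sigma$ on the chart then satisfies
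\begin{equation}\label{eq:cells}
\sigma(\mathcal A_a(x))\le\sigma(C(a))\le e^s\sigma(\mathcal A_a(x)),
\end{equation}
except for $x$ in a set of $\sigma$-measure at most $Ce^{-s}$. The same holds for $b$.

Suppose $\eta$ refines $\cZ_L$, and let $\hmu_Z$ be the projection of $\mu(\,\cdot\mid Z)$ to $M$. Conditioning on $\eta$ and $\mathcal A_a$, we get
\[
\int\frac{\hmu_Z(\mathcal A_b(x)\mid\mathcal A_a(x))}{\sigma_p^\eta(\mathcal A_b(x)\mid\mathcal A_a(x))}\,d\mu(p\mid Z)\le1 .
\]
Apply Markov's inequality and \eqref{eq:cells}, with $s=\sqrt L$. This gives $I^\eta(a,b)\lesssim I^{\cZ_L}(a,b)$.

It remains to compare a fixed partition $\eta$ with $\eta\vee\cZ_L$. We have $\sigma_p^{\eta\vee\cZ_L}=\psi\,\sigma_p^\eta$, and almost surely $x$ is a Lebesgue point of $\psi$ with $\psi(x)>0$. For fixed $L$, each box lies between two balls whose radii have a ratio independent of $t$. The ratio of the measures of these balls is tight by \eqref{eq:doubling}. So the ratio of the two measures of each box tends to $\psi(x)$ in probability as $T\to\infty$. Hence $I^{\eta\vee\cZ_L}(a,b)\approx I^\eta(a,b)$.

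For the trivial partition this says $I^{\cZ_L}\approx I^0$. Now \eqref{eq:I0} gives both assertions.
\end{proof}

In particular $I^\eta(a-\eps\one,a+\eps\one)\lesssim2d\eps$. So the sets in \eqref{eq:sandwich} may be replaced by boxes for all these partitions.

For the rest of the proof we assume $(\ast_2)$. The atom $\eta_k(p)$ is tangent to $\bigoplus_{j\in J_k}E^j(p)$. So for large $t$, its intersection with $C(a)$ depends only on the coordinates $a_j$ with $j\in J_k$. Lemma~\ref{lem:compare} then gives
\begin{equation}\label{eq:leaf}
I^{\eta_k}(a,b)\lesssim\sum_{j\in J_k}(b_j-a_j)\gamma_j\qquad\text{if }a_j\le b_j\text{ for all }j\in J_k .
\end{equation}

\subsection{Step 6: Equality along unstable manifolds}

\begin{lemma}\label{lem:ident}
For $k\le u$ we have $\E[\gamma_k]=\bg_k$, and for all $a,b\in\R^\ell$,
\[
I^{\eta_k}(a,b)\approx\sum_{j\le k}(b_j-a_j)\gamma_j .
\]
\end{lemma}

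\begin{proof}
Put $G_k(\tau)=\E[\gamma_1+\dots+\gamma_k\mid\tau]$. By \eqref{eq:leaf},
\[
\frac1L\big(\Phi^{\eta_k}(p,t+L)-\Phi^{\eta_k}(p,t)\big)\lesssim\gamma_1+\dots+\gamma_k .
\]
By Theorem~\ref{thm:LY}(2) and telescoping in $t$, the mean of the left side over any interval of values of $\tau$ tends to $\delta_k$. Hence $G_k\ge\delta_k$ almost everywhere.

For the reverse inequality, fix $\theta>0$ and put $n=\lceil\theta T\rceil$. Apply Lemma~\ref{lem:bowen} with $\eps=e^{-2L}$, and let $\eta$ be the partition generated by $\omega$, $\cP_n$ and $\cZ_L$. Put $\Delta=\Phi^0-\Phi^\eta$. Since $x$ is independent of $\omega$,
\[
\sigma_p^\eta(B)\le\frac{\hmu(B)}{\mu\big((\cP_n\vee\cZ_L)(p)\mid\omega\big)}
\]
for every ball $B$. Therefore, for all $t$,
\begin{equation}\label{eq:Delta}
\int\Delta(p,t)\,d\mu\le n(h+\eps)+O_L(1).
\end{equation}

Fix $\eps'>0$. Put $a_j=1$ for $j\le k$ and $a_j=-\eps'$ for $j>k$. On the event $\{\tau<\theta\lambda_k\}$, Lemma~\ref{lem:bowen}(2) shows that the restriction of $\sigma_p^\eta$ to $B(x,e^{-t})$ is carried by $C(a)$, outside a set of probability tending to zero. Apply Lemma~\ref{lem:compare} to $a$ and $(1+\eps')\one$, and then let $\eps'\to0$. On this event we obtain
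\[
\frac1L\big(\Phi^\eta(p,t+L)-\Phi^\eta(p,t)\big)\lesssim\sum_{j>k}\gamma_j .
\]
By \eqref{eq:I0}, on the same event,
\[
\frac1L\big(\Delta(p,t+L)-\Delta(p,t)\big)\gtrsim\gamma_1+\dots+\gamma_k .
\]

Multiply by $e^\tau$ and integrate over $\{\tau<\theta\lambda_1\}$, using at each $\tau$ the largest admissible $k$. The left side telescopes in $t$. The lower endpoint contributes $O_L(1/T)$ by \eqref{eq:tail}, and the upper endpoint is bounded by \eqref{eq:Delta}. With $\lambda^+=\max\{\lambda,0\}$ and $\lambda_{u+1}^+=0$, we get
\[
\sum_{k\le u}\int_{\theta\lambda_{k+1}^+}^{\theta\lambda_k}G_k(\tau)\,d\tau\le\theta h=\theta\sum_{k\le u}(\lambda_k-\lambda^+_{k+1})\delta_k .
\]
The last equality is Theorem~\ref{thm:LY}(4). Since $G_k\ge\delta_k$ and $\theta$ is arbitrary, $G_k=\delta_k$ almost everywhere. So $\E[\gamma_k]=\bg_k$.

Now let $s\in\N$. Consider \eqref{eq:leaf} for the pair $(-s\one,s\one)$, with the boxes replaced by balls. Both sides are uniformly integrable, and both have limiting mean $2s\delta_k$. So it is an equality. For $a\in[-s,s]^\ell$, the inequalities for $(-s\one,a)$ and $(a,s\one)$ add up to this equality, so each of them is an equality too. Subtracting these equalities for $a$ and for $b$ proves the lemma.
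\end{proof}

\subsection{Step 7: Decorrelation, and the proof of part (4)}
Part (2) controls $\lambda\cdot\gamma$ only on average, and $\gamma$ need not be constant. We must therefore show that the average is also controlled where $\gamma_i<d_i$. The reason is that the dynamics moves different Oseledets directions through the scales at different speeds.

We first regularize $\Phi_k=\Phi^{\eta_k}$. For $\lambda_k\ne0$, put
\[
\tilde\Phi_k(p,t)=\inf_{s\ge0}\big(\Phi_k(p,t-s)+(D+1)s\big),\qquad\Psi_k(p,t)=\tilde\Phi_k(p,t)-\delta_kt .
\]
The function $\tilde\Phi_k$ is $(D+1)$-Lipschitz in $t$. By \eqref{eq:tail}, $\Phi_k-\tilde\Phi_k$ is tight, uniformly in $t$. So $|\Psi_k(p,t)|\le C(1+|t|)$, and $\Psi_k(p,t)/t\to0$ in probability as $t\to\infty$.

The measure $\sigma^{\eta_k}_{F_kp}$ is the image of $\sigma_p^{\eta_k}$ conditioned on $(F_k^{-1}\eta_k)(p)$. Let $I^*(p)$ be the supremum in \eqref{eq:max} for this measure and this partition. It is integrable, by Theorem~\ref{thm:LY}(3). Let $\kappa$ be evaluated at the map by which $F_k$ acts on the fiber. Then, for all $t$,
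\[
\Phi_k(p,t-\kappa)-I^*(p)\le\Phi_k(F_kp,t)\le\Phi_k(p,t+\kappa)+I^*(p).
\]
The same inequalities hold for $\tilde\Phi_k$. Hence there is $G\in L^1(\mu)$ with
\begin{equation}\label{eq:major}
|\Psi_k(Fp,t)-\Psi_k(p,t)|\le G(p)\qquad\text{for all }t .
\end{equation}

Define the difference quotients
\begin{align*}
\partial_t\Psi&=\tfrac1L\big(\Psi(p,t+L)-\Psi(p,t)\big),&
\bar\partial_t\Psi&=\tfrac1L\big(\Psi(p,t)-\Psi(p,t-L)\big),\\
\partial_n\Psi&=\tfrac1L\big(\Psi(F^Lp,t)-\Psi(p,t)\big),&
\bar\partial_n\Psi&=\tfrac1L\big(\Psi(p,t)-\Psi(F^{-L}p,t)\big).
\end{align*}
For $\Psi=\Psi_k$, the first two are bounded. By \eqref{eq:major}, the last two are dominated by ergodic averages of $G$, so they are uniformly integrable.

\begin{lemma}\label{lem:divcurl}
Let $\Psi$ and $\Psi'$ be linear combinations of the $\Psi_k$. For each $L$, as $T\to\infty$,
\[
\E[\partial_t\Psi\cdot\partial_n\Psi']-\E[\bar\partial_n\Psi\cdot\bar\partial_t\Psi']\longrightarrow0 .
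\]
\end{lemma}

\begin{proof}
Put $Y=\bar\partial_n\Psi$. It is dominated by an integrable function $G_L(p)$. By invariance of $\mu$,
\[
L\,\E[\partial_t\Psi\cdot\partial_n\Psi']=\E[Y(p,t)\Psi'(p,t)]-\E[Y(p,t+L)\Psi'(p,t)].
\]
Since $t$ is exponential with mean $T$,
\[
\E[Y(p,t+L)\Psi'(p,t)]=e^{L/T}\,\E[Y(p,t)\Psi'(p,t-L)1_{t>L}].
\]
This differs from $\E[Y(p,t)\Psi'(p,t-L)]$ by at most
\[
O_L(1/T)\,\big(1+\E\big[G_L(p)\,|\Psi'(p,t-L)|\big]\big).
\]
Now $|\Psi'(p,t-L)|/T$ is bounded by $C_L(1+\tau)$ and tends to zero in probability. So the error tends to zero by dominated convergence.
\end{proof}

We next compute the difference quotients. Atoms of $\eta_k$ are neighborhoods in their leaves. So for small $r$,
\[
\sigma^{\eta_k}_{F^{\pm L}p}\big(B(f^{\pm L}x,r)\big)=c_\pm\,\sigma_p^{\eta_k}\big((f^{\pm L})^{-1}B(f^{\pm L}x,r)\big),
\]
where $c_\pm$ does not depend on $r$. Up to sign, $\log c_\pm$ is a Birkhoff sum of the information function of $F_k^{-1}\eta_k$ given $\eta_k$. By Theorem~\ref{thm:LY}(3), $\frac1L\log c_\pm\to\pm\sum_{j\in J_k}\lambda_j\bg_j$. Using \eqref{eq:sandwich}, we get
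\[
\partial_n\Psi_k\approx I^{\eta_k}(0,\lambda)-\sum_{j\in J_k}\lambda_j\bg_j,\qquad
\bar\partial_n\Psi_k\approx I^{\eta_k}(-\lambda,0)-\sum_{j\in J_k}\lambda_j\bg_j .
\]
Put $g_j=\gamma_j-\bg_j$ for $\lambda_j\ne0$. For $\lambda_k>0$, Lemma~\ref{lem:ident} gives
\begin{equation}\label{eq:gradu}
\partial_t\Psi_k\approx\bar\partial_t\Psi_k\approx\sum_{j\le k}g_j,\qquad
\partial_n\Psi_k\approx\bar\partial_n\Psi_k\approx\sum_{j\le k}\lambda_jg_j .
\end{equation}
For $\lambda_k<0$, the inequality \eqref{eq:leaf} gives
\begin{equation}\label{eq:grads}
\bar\partial_t\Psi_k\lesssim\sum_{j\ge k}g_j,\qquad\partial_n\Psi_k\gtrsim\sum_{j\ge k}\lambda_jg_j .
\end{equation}

Suppose now that $\hmu$ is not SRB. By Proposition~\ref{prop:SRB} and Theorem~\ref{thm:LY}(4), there is $i\le u$ with $\bg_i<d_i$. Put $w=d_i-\gamma_i\ge0$. By Lemma~\ref{lem:ident}, $\E[w]=d_i-\bg_i>0$.

Let $\Psi=\Psi_i-\Psi_{i-1}$, with $\Psi_0=0$. By \eqref{eq:gradu}, $\partial_t\Psi\approx g_i$ and $\bar\partial_n\Psi\approx\lambda_ig_i$. Put
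\[
\mathcal D_k=\lambda_i\bar\partial_t\Psi_k-\partial_n\Psi_k .
\]
In each product in Lemma~\ref{lem:divcurl}, one factor is bounded and the other is uniformly integrable. So that lemma, with $\Psi'=\Psi_k$, gives $\E[g_i\mathcal D_k]\to0$. Also $\E[\mathcal D_k]\to0$, by invariance of $\mu$ and telescoping in $t$. Since $w+g_i$ is constant, we conclude that $\E[w\mathcal D_k]\to0$.

Put $e_j=\E[wg_j]$. Because $w\ge0$, the relations \eqref{eq:gradu} and \eqref{eq:grads} give
\[
\sum_{j\le k}(\lambda_i-\lambda_j)e_j=0\quad(\lambda_k>0),\qquad
\sum_{j\ge k}(\lambda_i+|\lambda_j|)e_j\ge0\quad(\lambda_k<0).
\]
The first family of relations shows that $e_j=0$ for all $j\le u$ with $j\ne i$. Also $e_i=-\Var(\gamma_i)$, since $\E[g_i]=0$.

Over the negative exponents, the ratio $|\lambda_j|/(\lambda_i+|\lambda_j|)$ is positive and increasing in $j$. So $\sum_{\lambda_j<0}|\lambda_j|e_j$ is a positive combination of the sums in the second family, and it is non-negative.

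Finally, $\sum_{\lambda_j\ne0}\lambda_j\bg_j=0$ by Theorem~\ref{thm:LY}(4). Therefore
\[
\E[w\;\lambda\cdot\gamma]=\sum_{\lambda_j\ne0}\lambda_je_j\le-\lambda_i\Var(\gamma_i).
\]
This proves part (4) and completes the proof of Lemma~\ref{lem:main}. \qed

\section{Proof of Theorem \ref{thm:ac}}

Alberti and Marchese \cite{AM} associate to a Radon measure $\sigma$ on $\R^d$ its \emph{decomposability bundle} $\mathcal V(\sigma,x)$. It is the smallest measurable field of subspaces that contains the tangents of every family of rectifiable curves whose integrated length measure is absolutely continuous with respect to $\sigma$. The definition is natural under $C^1$ diffeomorphisms, so it makes sense on $M$. We use three facts. The first two are in \cite[Proposition 2.9]{AM}. The third is the theorem of De Philippis and Rindler \cite{DPR}, combined with \cite[Theorem 1.1]{AM}.
\begin{enumerate}
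\item[(a)] If $\sigma'\ll\sigma$, then $\mathcal V(\sigma',x)=\mathcal V(\sigma,x)$ for $\sigma'$-a.e.\ $x$.
\item[(b)] Suppose $\sigma=\int\sigma_s\,ds$, where each $\sigma_s$ is absolutely continuous with respect to volume on a $C^1$ submanifold $N_s$. Then $T_xN_s\subset\mathcal V(\sigma,x)$ for a.e.\ $s$ and $\sigma_s$-a.e.\ $x$.
\item[(c)] If $\mathcal V(\sigma,x)=\R^d$ for $\sigma$-a.e.\ $x$, then $\sigma$ is absolutely continuous.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:ac}]
By Theorem~\ref{thm:main}, $\hmu$ is SRB. By Lemma~\ref{lem:fur} and (a), $\mathcal V=\mathcal V(\hmu,\cdot)$ is an invariant subbundle. Apply (b) to $\hmu=\int\sigma_p^{\eta_u}\,d\mu(p)$. This shows that $\mathcal V$ almost surely contains $E^u\ne0$. Either $\mathcal V$ is proper, or $\hmu$ is absolutely continuous by (c). This proves (1).

Now suppose a smooth volume is preserved. Then $\beta(TM)=0$. By hypothesis $\beta(U)>0$ for every proper invariant subbundle $U$. So $\hmu$ is almost surely invariant, by Theorem~\ref{thm:stiff}.

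Thus $\hmu$ is also an ergodic stationary measure for the walk by the inverse maps. For that walk it has entropy $h$ and exponents $-\lambda_j$. Since
\[
h=\sum_{\lambda_j>0}\lambda_jd_j=\sum_{\lambda_j<0}|\lambda_j|d_j,
\]
Proposition~\ref{prop:SRB} shows that it is SRB for the inverse walk too. By (b), $\mathcal V$ contains every $E^j$ with $\lambda_j\ne0$. Hence $\beta(\mathcal V)=0$. So $\mathcal V$ is not proper, and $\hmu$ is absolutely continuous by (c).

The density of $\hmu$ with respect to the invariant volume is an almost surely invariant function. By ergodicity it is constant on the set where it is positive. This proves (2).
\end{proof}

\end{document}
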